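\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\NIP}[1]{\textup{NIP}$_{#1}$}
\newcommand{\IP}[1]{\textup{IP}$_{#1}$}
\newcommand{\NTP}{\textup{NTP}$_2$}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{con}[thm]{Conjecture}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\title{NIP$_n$ fields, with and without valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

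\begin{abstract}
We show that a henselian valued field is \NIP n as soon as its underlying pure field is, which proves the \NIP n Henselian Expansion Conjecture. Assuming the Lang--Vojta conjecture for complex varieties, we also construct a strictly \NIP n pure field for every $n\geq2$, and an infinite stable field which is not separably closed.
\end{abstract}

\maketitle

\section{Introduction}

Our first aim is to extend the classification of \NIP n henselian valued fields to the underlying pure fields:

\begin{thm}\label{main}
Let $(K,v)$ be a henselian valued field and let $n\geq1$. The following are equivalent:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $K$ is \NIP n in the language of rings;
\item $(K,v)$ is \NIP n;
\item the residue field $k_v$ is \NIP n, and one of the following holds:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $(K,v)$ has equal characteristic, and is trivially valued or SAMK;
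\item $(K,v)$ has mixed characteristic $(0,p)$, $v_p$ is finitely ramified, and $(k_p,\overline v)$ is as in \textup{(a)};
\item $(K,v)$ has mixed characteristic $(0,p)$ and $(k_0,\overline v)$ is AMK.
\end{enumerate}
\end{enumerate}
\end{thm}

The terms in (iii) are recalled in Section \ref{notations}. The equivalence of (ii) and (iii) is the main theorem of Boissonneau \cite{Boi}. The implication from (i) to (ii) is the Henselian Expansion Conjecture \cite[Conj.~2.7]{Boi}. It was known for $n=1$ \cite{Jah} and in positive residue characteristic \cite[Cor.~4.9]{Boi}. We prove the remaining case, residue characteristic $0$, and the proof also applies to \NTP.

The next question is whether Theorem \ref{main} has any instances beyond $n=1$. The \NIP n Fields Conjecture predicts that it does not: every \NIP n field should be NIP. We have not decided this unconditionally, but we show that it contradicts a standard conjecture of complex geometry.

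\begin{con}[Lang--Vojta]\label{LV}
Let $X$ be a smooth complex projective variety of general type and $H$ an ample divisor on $X$. There are a proper closed subset $Z\subset X$ and $\varepsilon>0$ such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item every subvariety of $X$ not contained in $Z$ is of general type;
\item every curve $C\subset X$ not contained in $Z$, of geometric genus $g$, satisfies $2g-2\geq\varepsilon\,H\cdot C$.
\end{enumerate}
\end{con}

Part (a) is Lang's geometric conjecture \cite{Lang}, and (b) is algebraic hyperbolicity in the sense of Demailly \cite{Dem} outside $Z$. See \cite{Jav} for a survey.

\begin{thm}\label{second}
Assume Conjecture \ref{LV}.
\begin{enumerate}
\item For every $n\geq2$ there is a pure field of characteristic $0$ which is \NIP n and has \IP{n-1}.
\item There is a stable field of characteristic $0$ which is not separably closed and has no non-trivial henselian valuation.
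\end{enumerate}
\end{thm}

Thus Conjecture \ref{LV} refutes the \NIP n Fields Conjecture, Shelah's conjecture on NIP fields, and the Stable Fields Conjecture. Conjecture \ref{LV} is open, so Theorem \ref{second} is conditional. Theorem \ref{main} is unconditional.

\subsection{Earlier work}

Anscombe and Jahnke classified NIP henselian valued fields \cite{AJ24}. Jahnke's proof that henselian expansions preserve NIP \cite{Jah} uses external definability and Shelah's expansion theorem. That theorem is not available for \NIP n, and we approximate the valuation by definable ones instead. Our formulas are of the kind used by J.~Robinson, Ax, Koenigsmann and Hong, and Beth's theorem is a familiar tool in this subject; see \cite{FJ,JK}. Fields elementarily equivalent to henselian fields with divisible value group already appear as the obstruction to definability in \cite{AJ18}.

Chernikov and Hempel give evidence for the \NIP n Fields Conjecture in \cite{CH}. The Stable Fields Conjecture is known for large fields \cite{JTWY}, for strongly stable fields \cite{JY26}, and in positive characteristic \cite{CFTY}. The field $\mathbb C(t)$, once a candidate counterexample, is unstable \cite{CFTY,DF}. Our construction is an amalgamation in the style of Hrushovski. Its closest precedent that we know is the curve-excluding fields of Johnson and Ye \cite{JY}. Combining Lang's conjecture with fibered powers to get uniform finiteness is an idea of Caporaso, Harris and Mazur \cite{CHM}.

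Section \ref{sec-back} recalls what we need on \NIP n fields, and Section \ref{sec-hens} proves Theorem \ref{main}. Section \ref{sec-transfer} gives a transfer theorem, which we use in Section \ref{sec-field} to prove Theorem \ref{second}.

\subsection{Heuristic}

Suppose that $v$ has residue characteristic $0$ and is not definable. If some definable henselian valuation refines $v$, we recover $k_v$ from its residue field by transfer. Otherwise $v$ has definable coarsenings which differ from it by more and more divisible groups, and any given formula fails to distinguish their residue fields from $k_v$.

For Theorem \ref{second}, we start from a base field and freely add generic points to all varieties with no quotient of general type. Types are then controlled by isomorphism types of subfields, and the fibered power theorem shows that there are few of them. The base field can be made to encode a hypergraph.

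\subsection{Notations}\label{notations}

A valuation $v$ has ring $\cO_v$, value group $\Gamma_v$ and residue field $k_v$. The valuation it induces on the residue field of a coarsening is $\overline v$. In mixed characteristic, $v_0$ is the finest coarsening of $v$ with residue characteristic $0$ and $v_p$ is the coarsest one with residue characteristic $p$; their residue fields are $k_0$ and $k_p$. Finitely ramified means that only finitely many values lie between $0$ and the value of $p$.

(S)AMK stands for (separably) algebraically maximal Kaplansky. That is, there is no proper immediate (separable) algebraic extension and, in residue characteristic $p>0$, the value group is $p$-divisible and the residue field has no finite extension of degree divisible by $p$. Definable means definable with parameters.

\section{Background on NIP$_n$ fields}\label{sec-back}

\subsection{Definitions and conjectures}

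A formula $\varphi(x_0;x_1,\dots,x_n)$ has \IP n if in some model there are $(a^j_i)_{i<\omega}$ for $1\leq j\leq n$, and $(b_J)_{J\subset\omega^n}$, such that $\varphi(b_J;a^1_{i_1},\dots,a^n_{i_n})$ holds exactly when $(i_1,\dots,i_n)\in J$. A structure is \NIP n if no formula has \IP n, and strictly \NIP n if moreover some formula has \IP{n-1}. For $n\geq2$, the random $n$-hypergraph is strictly \NIP n \cite{CPT}.

A structure is \NTP{} if there is no array of instances $\varphi(x,a_{ij})$, $i,j<\omega$, whose rows are pairwise inconsistent and whose paths are consistent. Both properties pass to interpretable structures, and their failure is witnessed by arbitrarily large finite patterns.

Shelah's \NIP n conjecture says that an infinite \NIP n field is separably closed, is real closed, or has a non-trivial henselian valuation. The Stable Fields Conjecture says that infinite stable fields are separably closed.

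\subsection{Henselian fields}

\begin{fact}\label{hfacts}
Let $(K,v)$ be henselian.
\begin{enumerate}
\item Conditions \textup{(ii)} and \textup{(iii)} of Theorem \ref{main} are equivalent. In positive residue characteristic, \textup{(i)} implies \textup{(ii)} \cite[Thm.~1.1, Cor.~4.9]{Boi}.
\item In residue characteristic $0$, $(K,v)$ is \NIP n if $k_v$ is, by \textup{(1)}. The same holds for \NTP{} \cite[Thm.~7.6]{Che}.
\item If $k_v$ is not separably closed, $v$ is comparable with every henselian valuation on $K$ \cite[\S4.4]{EP}.
\item In residue characteristic $0$, $k_v$ lifts to a subfield of $\cO_v$. Moreover, a henselian extension of $(K,v)$ is elementary if the extensions of residue fields and of value groups are \cite{vdD}.
\end{enumerate}
\end{fact}

\section{NIP$_n$ henselian expansions}\label{sec-hens}

For a prime $p$ and $t\in K^\times$, put
\[I_{p,t}=\{x\in K: 1+tx^p\text{ is a $p$-th power}\},\qquad R_{p,t}=\{z\in K: zI_{p,t}\subset I_{p,t}\}.\]

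\begin{lem}\label{robinson}
Let $v$ be henselian of residue characteristic $0$, and suppose $\gamma=v(t)\notin p\Gamma_v$. Then $R_{p,t}$ is the ring of a coarsening of $v$, and the corresponding convex subgroup does not contain $\gamma$.
\end{lem}

\begin{proof}
For $x\neq0$, the value $v(tx^p)$ is not in $p\Gamma_v$. If it is positive, $1+tx^p$ is a $p$-th power by Hensel's lemma. If it is negative, it equals $v(1+tx^p)$, so $1+tx^p$ is not a $p$-th power. Hence $I_{p,t}=\{x:\gamma+pv(x)>0\}$, and $R_{p,t}$ is a ring containing $\cO_v$. Its convex subgroup is the stabilizer of $\{\alpha:\gamma+p\alpha>0\}$. This set contains exactly one of $0$ and $-\gamma$, so $\gamma$ does not stabilize it.
\end{proof}

\begin{prop}\label{dichotomy}
Let $(K,v)$ be henselian of residue characteristic $0$, with $k_v$ not algebraically closed. After replacing $(K,v)$ by an elementarily equivalent valued field, one of the following holds, where definability refers to the language of rings.
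\begin{enumerate}[label=\textup{(\Alph*)}]
\item Some definable henselian valuation $u$ of residue characteristic $0$ has $\cO_u\subset\cO_v$.
\item The field $k_v$ has a henselian valuation of residue characteristic $0$ with non-trivial divisible value group. Moreover, for every $N\geq1$, $v$ has a definable coarsening whose convex subgroup is $N$-divisible.
\end{enumerate}
\end{prop}

\begin{proof}
If $\cO_v$ is definable, (A) holds. Otherwise, by Beth's theorem, some field has two distinct valuations which both make it a model of the theory of $(K,v)$. They are comparable by Fact \ref{hfacts}(3). So we may assume that $K$ has a henselian valuation $w$ of residue characteristic $0$ with $\cO_w\subsetneq\cO_v$, and that $(K,v,w)$ is $\aleph_1$-saturated. Suppose that (A) fails.

Let $\Lambda\neq0$ be the value group of $\overline w$ on $k_v$, a convex subgroup of $\Gamma_w$. If $\gamma\in\Lambda\setminus p\Lambda$, then $\gamma\notin p\Gamma_w$. Lemma \ref{robinson} then gives a definable coarsening of $w$ whose convex subgroup omits $\gamma$, and so lies in $\Lambda$. This coarsening witnesses (A). Hence $\Lambda$ is divisible, which is the first half of (B).

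Fix a prime $p$. Consider the partial type in $t$ saying that $R_{p,t}$ is a henselian valuation ring of residue characteristic $0$, and that $\cO_v\not\subset R_{p,t}$. A realization would witness (A), by Fact \ref{hfacts}(3). By saturation, there is therefore a ring formula $\theta_p(t)$ which implies $\cO_v\subset R_{p,t}$, and which holds whenever $R_{p,t}$ is a henselian valuation ring of residue characteristic $0$. Put
\[R_p=\bigcap_{K\models\theta_p(t)}R_{p,t},\]
the empty intersection being $K$. This is a definable ring containing $\cO_v$; let $\Delta_p$ be its convex subgroup. If $v(t)\notin p\Gamma_v$, then Lemma \ref{robinson} shows that $\theta_p(t)$ holds and that $v(t)\notin\Delta_p$. So $\Delta_p\subset p\Gamma_v$, and $\Delta_p$ is $p$-divisible by convexity. The ring $\bigcap_{p\mid N}R_p$ is the required coarsening.
\end{proof}

\begin{lem}\label{localAKE}
For every ring formula $\varphi$ there is $N\geq1$ with the following property. Let $E\subset F$ be an extension of henselian valued fields with the same residue field, of characteristic $0$. Suppose that the value group of $E$ is non-trivial and divisible, and that the value group of $F$ is $N$-divisible. Then $E$ and $F$ agree on $\varphi(a)$ for all tuples $a$ from $E$.
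\end{lem}

\begin{proof}
Otherwise take a non-principal ultraproduct of counterexamples for $N=m!$, $m<\omega$. Both value groups become non-trivial and divisible, so the extension is elementary by Fact \ref{hfacts}(4). This is a contradiction.
\end{proof}

\begin{thm}\label{char0}
Let $(K,v)$ be henselian of residue characteristic $0$. If the pure field $K$ is \NIP n, respectively \NTP, then so is $(K,v)$.
\end{thm}

\begin{proof}
By Fact \ref{hfacts}(2), it suffices to show that $k_v$ has the property. We may assume that $k_v$ is not algebraically closed, and apply Proposition \ref{dichotomy}.

In case (A), $k_u$ is interpretable in $K$, so it has the property. It is the residue field of the henselian valuation $\overline u$ on $k_v$, and Fact \ref{hfacts}(2) applies.

In case (B), let $\overline w$ be the given valuation on $k_v$, and suppose that $\varphi$ has \IP n in $k_v$. Take $N$ as in Lemma \ref{localAKE}, and a definable coarsening $u$ of $v$ with $N$-divisible convex subgroup $\Delta$. The field $F=k_u$ is interpretable in $K$. It carries the henselian valuation $\overline v$, with value group $\Delta$ and residue field $k_v$. Lift $k_v$ to a subfield $E\subset F$.

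The composition of $\overline v$ with $\overline w$ is a henselian valuation on $F$. Its value group is an extension of $\Delta$ by a divisible group, hence $N$-divisible. Its restriction to $E$ is $\overline w$, and $E$ and $F$ have the same residue field. By Lemma \ref{localAKE}, every finite pattern for $\varphi$ in $E$ is also one in $F$. So $F$ has \IP n, a contradiction.

For \NTP, argue in the same way with an $N$ which works for both $\varphi(x,y)$ and $\exists x\,(\varphi(x,y)\wedge\varphi(x,y'))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Clearly (ii) implies (i). The rest is Fact \ref{hfacts}(1) and Theorem \ref{char0}.
\end{proof}

\begin{cor}
Shelah's \NIP n conjecture implies that every \NIP n field is NIP.
\end{cor}

\begin{proof}
By \cite[Prop.~2.8]{Boi}, this holds under the Henselian Expansion Conjecture, which is part of Theorem \ref{main}.
\end{proof}

\section{NIP$_n$ transfer over a predicate}\label{sec-transfer}

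Let $T$ be a complete theory of fields, with extra structure, in a countable language. Let $D$ be a $\emptyset$-definable set, and let $\cD$ be a structure on $D$ whose basic relations are $\emptyset$-definable.

\begin{dfn}
A \emph{closure system over $\cD$} singles out certain subfields of each model $M$ of $T$, called \emph{admissible}, subject to the following conditions.
\begin{enumerate}[label=(C\arabic*)]
\item The pairs $(M,A)$ with $A$ admissible form an elementary class. Intersections of admissible subfields are admissible, and the smallest one, $M_0$, satisfies $D\subset M_0\subset\dcl(D)$.
\item Let $A$ be admissible. Every countable tuple extends to a countable tuple $b$ such that $F(b)$ is admissible whenever $F\subset A$ is admissible and the ideal of $b$ over $A$ is defined over $F$.
\item Let $M$ be $\aleph_1$-saturated. Every automorphism of $\cD$ is an elementary map in $M$. So is every field isomorphism between admissible subfields, countably generated over $M_0$, which restricts to an elementary permutation of $M_0$.
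\end{enumerate}
\end{dfn}

This is a form of stability over a predicate. The first step of the next proof follows \cite[Appendix]{CH99}.

\begin{prop}\label{transfer}
Suppose that $T$ has a closure system over $\cD$. If $\cD$ is \NIP n, respectively stable, then so is $T$.
\end{prop}

\begin{proof}
\emph{Step 1: if $A$ is admissible, the trace on $A$ of any formula $\varphi(b,y)$ is the trace of a formula with parameters in $A$.}

By (C1), we may assume that $(M,A)$ is $\aleph_1$-saturated and that $M$ is strongly $\aleph_1$-homogeneous. Extend $b$ as in (C2), and let $A_0\subset A$ be a countable field over which the ideal of $b$ over $A$ is defined.

Let $a,a'$ be tuples from $A$ with the same type over $A_0$, and let $\sigma$ be an automorphism over $A_0$ taking $a$ to $a'$. Let $F$ be the smallest admissible field containing $A_0$ and $a$. It is countably generated over $M_0$ by (C2), and both $F$ and $\sigma F$ lie in $A$. So $\sigma|_F$ extends to an isomorphism $F(b)\to(\sigma F)(b)$ fixing $b$. This map is elementary by (C2) and (C3). Thus the truth of $\varphi(b,a)$, for $a$ in $A$, depends only on $\tp(a/A_0)$. By saturation of the pair, it depends on a single formula over $A_0$.

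\emph{Step 2: definable subsets of $D^m$ are definable in $\cD$.}

By Step 1 with $A=M_0$, they are definable with parameters from $D$. By (C3), applied in a model where $\cD$ is strongly homogeneous, the type of a tuple in $\cD$ determines its type in $M$. Compactness gives the claim.

\emph{Step 3: moving variables into $D$.}

Any countable set lies in an admissible field $A=M_0(E)$ with $E$ countable. Since $M_0\subset\dcl(D)$, Step 1 gives:
\begin{itemize}
\item[$(*)$] for each $\varphi(b,y)$ there are a formula $\psi(z,y)$ over $E$ and a tuple $c$ from $D$ such that $\varphi(b,y)$ and $\psi(c,y)$ agree on $A$.
\end{itemize}
There are only countably many such $\psi$.

Suppose that $\varphi(x_0;x_1,\dots,x_n)$ has \IP n, with witnesses $a^j_i$ and $b_J$. Choose $A$ containing the $a^j_i$, and choose disjoint infinite sets $W_\psi\subset\omega$. Suppose that no $\psi(z;x_1,\dots,x_n)$ has \IP n with $z$ ranging in $D$. Then for each $\psi$ some $J_\psi\subset W_\psi^n$ is not cut out on $W_\psi^n$ by any $\psi(c;\cdot)$. For $J=\bigcup_\psi J_\psi$, the tuple $b_J$ contradicts $(*)$. So we may assume that $x_0$ ranges in $D$.

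Now fix $j\geq1$. By compactness, choose witnesses whose $j$-th sequence is uncountable while the others are countable. Choose $A$ containing these other sequences; it contains the $b_J$ as well. Apply $(*)$ to each $a^j_i$. Infinitely many $i$ give the same $\psi$, and replacing these $a^j_i$ by the corresponding tuples from $D$ yields an \IP n pattern for $\psi$. After doing this for every $j$, all variables range in $D$. By Step 2, $\cD$ has \IP n.

If $\varphi$ has the order property, choose $(b_r)_{r\in\mathbb R}$ and $(a_q)_{q\in\mathbb Q}$ such that $\varphi(b_r,a_q)$ holds exactly when $q<r$. The same pigeonhole argument moves the first variable into $D$. By symmetry it then moves the second, so $\cD$ is unstable.
\end{proof}

Our first application is a variant of the $H$-structures of \cite{BV}. Let $k$ be a countable algebraically closed field of characteristic $0$. Let $H\subset k$ be an infinite algebraically independent set over which $k$ has infinite transcendence degree. Fix $n\geq2$, and let $R$ be either a random $n$-hypergraph on $H$ or the empty relation. We name the elements of $\Qb$.

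\begin{cor}\label{base}
The structure $(k,H,R)$ is \NIP n, and it is stable if $R$ is empty.
\end{cor}

\begin{proof}
Take $\cD=(H,R)$, and call a subfield admissible if it contains $\Qb$ and $H$. Conditions (C1) and (C2) are clear. Automorphisms of $\cD$ extend to $M_0=\Qb(H)$. An $\aleph_1$-saturated model is algebraically closed, of uncountable transcendence degree over $M_0$. So the isomorphisms between countably generated extensions of $M_0$ which extend such an automorphism form a back-and-forth system. This gives (C3), and Proposition \ref{transfer} applies.
\end{proof}

\section{A strictly NIP$_n$ field, modulo Lang--Vojta}\label{sec-field}

In this section we assume Conjecture \ref{LV}, and all fields contain $\Qb$.

\subsection{Varieties of general type}

Varieties are integral. General type and canonical volume refer to a smooth projective model, and points count as being of general type. An extension $E/F$ is \emph{of general type} if it is the function field of an $F$-variety whose geometric components are of general type; this includes finite extensions.

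The following results are proved over $\mathbb C$. By the Lefschetz principle they hold over any algebraically closed field of characteristic $0$.

\begin{fact}\
\begin{enumerate}[label=\textup{(G\arabic*)}]
\item A fibration with base and generic fiber of general type has total space of general type \cite[Satz~III]{Vie}. Hence a tower of extensions of general type is of general type.
\item In a family of varieties, the canonical volume of the geometric fibers is a constructible function on the base \cite{Siu}.
\item There are finitely many dominant rational maps from a given variety to a given variety of general type \cite{KO}. In particular, no new ones appear over a larger algebraically closed field.
\item Varieties of general type of fixed dimension and bounded volume are birational to projective varieties of bounded degree \cite{HM}.
\item Let $\cT\to S$ be a family of positive-dimensional varieties of general type. For some $N$, there are a dense open subset $U$ of the fibered power $\cT^N_S$ and a dominant morphism $\mu\colon U\to W$, with $W$ of general type, having the following property. If two geometric points $(s,p_1,\dots,p_N)$ and $(s',p'_1,\dots,p'_N)$ of $U$ have the same image, then some birational map $\cT_s\dashrightarrow\cT_{s'}$ is a local isomorphism at each $p_j$ and sends it to $p'_j$ \cite[Thms.~0.1 and 3.1]{Abr}.
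\end{enumerate}
\end{fact}

Let $C_\star$ be the curve $y^2=x^8+1$, of genus $3$. For a tuple $x$ of rational functions on a smooth projective curve, let $h(x)$ be the degree of its polar divisor.

\begin{dfn}
A \emph{hyperbolic family} is a morphism $\pi\colon X\to B$ between closed subvarieties of affine spaces over $\Qb$, for which there is a constant $c$ such that, over every algebraically closed field $\Omega$:
\begin{enumerate}[label=(H\arabic*)]
\item every subvariety of a fiber $X_u$, $u\in B(\Omega)$, is of general type;
\item $h(x)\leq c\,(g(C)+h(\pi(x))+1)$ for every smooth projective curve $C$ over $\Omega$ and every $x\in X(\Omega(C))$.
\end{enumerate}
\end{dfn}

There are countably many hyperbolic families. The next lemma is the only direct use of Conjecture \ref{LV}.

\begin{lem}\label{families}
If $E/F$ is of general type, there are a hyperbolic family $X\to B$, a point $u\in B(F)$ and a point $x\in X_u(E)$ such that $E=F(x)$.
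\end{lem}

\begin{proof}
Descend $E/F$ to a finitely generated subfield of $F$ and spread it out. This gives a dominant morphism $\pi\colon X\to B$ of smooth affine $\Qb$-varieties, whose generic points are points $x$ and $u$ as in the statement. We may shrink $X$ and $B$ freely.

Adjoin $\sqrt{z^8+1}$ for each $z$ in a transcendence basis of $\Qb(B)$. After shrinking, this gives a finite \'etale cover $B'\to B$ with $B'$ of general type. By (G1), the components of $X'=X\times_BB'$ are of general type. Apply Conjecture \ref{LV} to smooth compactifications of them. Intersecting $Z$ with its conjugates, we may take it defined over $\Qb$; the conclusions then hold over every $\Omega$. Shrink $X$ so that $X'$ avoids $Z$. The geometric fibers of $\pi$ embed in $X'$, which gives (H1).

A point $x\in X(\Omega(C))$ lifts to $x'\in X'(\Omega(C'))$, where $C'\to C$ has bounded degree and is unramified outside the poles of $\pi(x)$. By Riemann--Hurwitz, $g(C')=O(g(C)+h(\pi(x))+1)$. By Conjecture \ref{LV}(b), the degree of $x'$ with respect to the ample divisor is $O(g(C'))$. The coordinates of $X$ are regular on $X'$, so $h(x)$ is bounded by a constant multiple of this degree. This gives (H2).
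\end{proof}

\subsection{Closed extensions}

We say that $F$ is \emph{closed} in $L$, and write $F\leq L$, if $L/F$ has no non-trivial subextension of general type. In that case $L/F$ is regular. By (H1) and Lemma \ref{families},
\begin{equation}\label{crit}
F\leq L\iff X_u(L)=X_u(F)\text{ for all hyperbolic $X\to B$ and all }u\in B(F).
\end{equation}
Hence closedness is a first-order property of pairs of fields. It is also transitive, and closed subfields are stable under intersections and directed unions.

\begin{lem}[Base change]\label{bc}
Let $L$ and $F'$ be linearly disjoint over $F$. Then $F\leq L$ if and only if $F'\leq F'L$.
\end{lem}

\begin{proof}
From right to left, use \eqref{crit} and $F'\cap L=F$.

Conversely, we may assume that $L=F(V)$ with $V$ geometrically integral. Suppose that $x\in X_u(F'(V))$ is non-constant, where $u\in B(F')$. Specializing the finitely many coefficients involved, we get a non-constant $x_1\in X_{u_1}(F_1(V))$, with $F_1/F$ finite Galois and $u_1\in B(F_1)$. The conjugates of $x_1$ generate an extension of $F_1$ which is of general type by (H1) and (G1). It is Galois stable, so it equals $F_1E$ for some $E$ with $F\subsetneq E\subset L$. Then $E/F$ is of general type, a contradiction.
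\end{proof}

Let $F=\prod_\cU F_i$ be an ultraproduct and $V$ a geometrically integral affine variety over $F$. Representing its equations, we obtain $F_i$-varieties $V_i$, geometrically integral for almost all $i$, and an inclusion $F(V)\subset\prod_\cU F_i(V_i)$.

\begin{lem}\label{bounded}
In this situation:
\begin{enumerate}
\item $F(V)\leq\prod_\cU F_i(V_i)$;
\item if $F\leq F(V)$, then $F_i\leq F_i(V_i)$ for almost all $i$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $V$ is a hypersurface, with $F(V)=F(t,y)$, where $t=(t_1,\dots,t_d)$ is a transcendence basis and $y$ has degree $\delta$ over $F(t)$. Put $L_i=F_i(V_i)$.

(1) Let $u\in B(F(V))$ and let $x=(x_i)\in X_u(\prod_\cU L_i)$. Fix $j$, and let $\Omega$ be an algebraic closure of $F_i(t_l:l\neq j)$. The algebra $L_i\otimes_{F_i(t)}\Omega(t_j)$ is a product of function fields of curves over $\Omega$. Their genera, and the heights of $y$ and $u_i$ on them, are bounded independently of $i$. By (H2), so are the heights of $x_i$.

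Let $z=(z_i)$ be a coordinate of $x$. For $l<\delta$, the traces $\Tr_{L_i/F_i(t)}(z_iy^l)$ thus have bounded degree in $t_j$. As this holds for every $j$, their limits lie in $F(t)$. The coordinates of $z$ in the basis $1,y,\dots,y^{\delta-1}$ are obtained from these traces by inverting the matrix $(\Tr(y^{l+l'}))$, whose entries are in $F(t)$. So $z\in F(V)$.

(2) By Lemma \ref{bc}, we may assume that the $F_i$ are algebraically closed. Suppose that almost every $V_i$ has a dominant rational map to a variety $Y_i$ of general type and dimension $e>0$. Its restriction to a general $e$-dimensional linear section of $V_i$ is dominant and generically finite. So the volume of $Y_i$ is at most that of the section, which is bounded by (G2). By (G4) and generic projection, we may take the $Y_i$ to be hypersurfaces of bounded degree. Their limit $Y$ is of general type by (G2), and the maps give an embedding $F(Y)\subset\prod_\cU L_i$. But $F\leq\prod_\cU L_i$ by (1) and transitivity, a contradiction.
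\end{proof}

The next lemma is the source of stability.

\begin{lem}\label{fg}
Let $F\leq L$, let $b$ be a finite tuple from $L$, and let $X\to B$ be hyperbolic. Let $\rho$ be a tuple of rational functions over $\Qb$. Then a single finitely generated subextension of $L/F$ contains the coordinates of all points of $X_{\rho(b,e)}(L)$, for all tuples $e$ from $F$ such that $\rho(b,e)$ is defined and lies in $B$.
\end{lem}

\begin{proof}
By Lemma \ref{bc} and the regularity of $L/F$, we may assume that $F$ is algebraically closed. Each $e$ then lifts to $C_\star^m(F)$, where $m$ is its length, and we regard it as a point there.

Suppose the lemma fails. Choose $t_i=(e_i,x_i)$, $i<\omega$, with $x_i\in X_{\rho(b,e_i)}(L)$ not rational over $F(b,x_0,\dots,x_{i-1})$. Subextensions of finitely generated extensions are finitely generated. So no finitely generated extension of $F$ contains infinitely many $t_i$.

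Let $Y$ be a minimal Zariski closed set over $L$ containing infinitely many $t_i$, and discard the other $t_i$. Every infinite set of the $t_i$ is dense in $Y$, so $Y$ is geometrically integral and of positive dimension. Its generic point $(e,x)$ satisfies $e\in C_\star^m$ and $x\in X_{\rho(b,e)}$. So $Y$ is of general type, by (H1) and (G1).

Spread $Y$ out to a family $\cT\to S$ over $F$, with $F(S)\subset L$, and take $\mu\colon U\to W$ as in (G5). By Lemma \ref{families}, we may shrink $W$ and $U$ so that all subvarieties of $W$ are of general type. Then $W(L)=W(F)$, since $F\leq L$.

By density, there are tuples $\xi=(t_{i_1},\dots,t_{i_N})$, with $i_1$ arbitrarily large, which define points of $U(L)$ over the generic point of $S$. For each of them, $\mu(\xi)$ is an $F$-point, so the fiber of $\mu$ above it has an $F$-point. By (G5), there is a birational map $\theta_\xi$ over $\overline L$ from $Y$ to an $F$-variety, which is a local isomorphism at $t_{i_1}$ and sends it to an $F$-point.

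Fix one such map $\theta\colon Y\dashrightarrow Y_0$. Both $Y$ and $\theta$ are defined over a finitely generated extension $E$ of $F$, and $\theta$ is a local isomorphism at all but finitely many $t_i$. For any $\xi$, the map $\theta_\xi\theta^{-1}$ is a birational map between $F$-varieties of general type, so it is defined over $F$ by (G3). For large $i_1$, it follows that $\theta(t_{i_1})\in Y_0(F)$, and hence that $t_{i_1}$ is rational over $E$. This holds for infinitely many $i_1$, a contradiction.
\end{proof}

\begin{cor}\label{closure}
Let $F\leq L$.
\begin{enumerate}
\item Every countable tuple from $L$ extends to a countable tuple $b$ with $F(b)\leq L$.
\item For every ultrafilter $\cU$, we have $F^\cU L\leq L^\cU$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Adjoin the generators given by Lemma \ref{fg}, for the countably many choices of a finite subtuple, a family and $\rho$. Repeat this $\omega$ times and use \eqref{crit}.

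(2) Any $u\in B(F^\cU L)$ has the form $\rho(b,e)$, with $b$ from $L$ and $e$ from $F^\cU$. Let $L_0$ be given by Lemma \ref{fg}, with $b$ in $L_0$. Then $X_u(L^\cU)=X_u(L_0^\cU)$, which equals $X_u(F^\cU L_0)$ by Lemma \ref{bounded}(1).
\end{proof}

\subsection{The construction}

Let $(k,H,R)$ be as in Corollary \ref{base}, and put
\[P=\{h_1+\dots+h_n: R(h_1,\dots,h_n)\}.\]
For $a\in k$ with $a^5\neq1$, let $C_a$ be the genus $2$ curve $y^2=(x^5-1)(x-a)$. Let $K_0=k(d_a:a\in P)$, where the $d_a$ are independent generic points of the curves $C_a$.

Given $K_m$, consider all geometrically integral affine $K_m$-varieties $V$ such that $K_m\leq K_m(V)$. Obtain $K_{m+1}$ by adjoining independent generic points $w_V$ of all of them. Let $K=\bigcup_mK_m$. By Lemma \ref{bc} and transitivity, $K_m\leq K_m(w_V)\leq K$ for each such $V$. In particular, $K_0\leq K$.

Expand $K$ by constants for $\Qb$, predicates for $k$, $H$ and $R$, and the two coordinates of $a\mapsto d_a$, set to $0$ outside $P$. Let $T$ be the theory of this structure.

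For $M\models T$, let $M_0$ be the field generated by $k(M)$ and the $d_a$, $a\in P(M)$. These are again independent generic points of the $C_a$. So every automorphism of $(k,H,R)(M)$ extends to the substructure $M_0$. Call a countable tuple $a$ from $M$ \emph{closed} if $M_0(a)\leq M$.

\begin{lem}\label{baseclosed}
If $M\models T$ and $N=M^\cU$, then $N_0\leq(M_0)^\cU$.
\end{lem}

\begin{proof}
Write $k$ for $k(M)$. Let $E$ be generated over $k$ by finitely many $d_a$, let $u\in B(E)$, and let $x\in X_u(M_0)$. Let $d_1,\dots,d_r$ be a minimal set of further generators such that $x$ is rational over $E(d_1,\dots,d_r)$. We claim that $r\leq\dim X$.

Put $F_j=E(d_{j+1},\dots,d_r)$ and let $Y_j$ be the locus of $x$ over $F_j$. It is geometrically integral and of general type. Suppose that $\dim Y_j=\dim Y_{j-1}$. Then $x$ defines a dominant rational map, over $F_j(d_j)$, from the product of the first $j-1$ curves to $Y_j$. By (G3) this map is defined over $F_j$. So $d_j$ is redundant, contrary to minimality. Hence the dimensions of the $Y_j$ increase strictly, which proves the claim.

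Now let $u\in B(N_0)$ and $x\in X_u((M_0)^\cU)$. By the claim, $u_i$ and $x_i$ are rational over the function field of a product of boundedly many curves $C_a$, for almost all $i$. Lemma \ref{bounded}(1), applied to these products, shows that $x$ is rational over $N_0$.
\end{proof}

\begin{lem}\label{types}
Whether a countable tuple is closed depends only on its type. In particular, $M_0\leq M$ for every $M\models T$.
\end{lem}

\begin{proof}
By the Keisler--Shelah theorem, it suffices to compare $M$ with an ultrapower $N=M^\cU$. If $a$ is closed in $N$, then it is closed in $M$ by \eqref{crit}, since $N_0(a)\cap M=M_0(a)$ by elementarity.

For the converse, first take the empty tuple. If $M_0\leq M$, then $N_0\leq(M_0)^\cU\leq N$ by Lemma \ref{baseclosed}. Since $K_0\leq K$, we conclude that $M_0\leq M$ in every model.

Now suppose that $F=M_0(a)\leq M$. The fields $F$ and $(M_0)^\cU$ are linearly disjoint over $M_0$, so $N_0F$ and $(M_0)^\cU$ are linearly disjoint over $N_0$. Therefore
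\[N_0(a)=N_0F\leq(M_0)^\cU F\leq F^\cU\leq N.\]
The first step uses Lemmas \ref{bc} and \ref{baseclosed}, the second Corollary \ref{closure}(2), and the third \L o\'s's theorem.
\end{proof}

\begin{lem}\label{rich}
Let $M\models T$ be $\aleph_1$-saturated, let $a$ be a closed countable tuple, and put $F=M_0(a)$. Every countably generated extension $F\leq F(w)$ embeds over $F$ as a closed subfield of $M$.
\end{lem}

\begin{proof}
After adding countably many elements of $M_0$ to $a$, the ideal of $w$ over $F$ is defined over $\Qb(a)$. We need a tuple $w'$ such that $(a,w')$ is closed and the ideal of $w'$ over $M_0(a)$ is generated by the same polynomials. Both conditions depend only on $\tp(a,w')$; for the first, this is Lemma \ref{types}. By saturation, it suffices to find $w'$ in any model of $T$, over any realization of $\tp(a)$. Let $\cU$ be a non-principal ultrafilter on $\omega$.

Suppose first that $w$ is finite, with locus $V$ over $\Qb(a)$. Realize $\tp(a)$ in $N=K^\cU$. Choose $m(i)$ so that $K_{m(i)}$ contains the $i$-th components of the first $i$ entries of $a$. Then $G=\prod_\cU K_{m(i)}$ contains $N_0(a)$, which is closed in $N$ and hence in $G$. By Lemma \ref{bc}, used in both directions, $G\leq G(V)$. By Lemma \ref{bounded}(2), $K_{m(i)}\leq K_{m(i)}(V_i)$ for almost all $i$. Put $w'=(w_{V_i})_i$. This is a generic point of $V$ over $G$, and
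\[N_0(a,w')\leq G(w')\leq\prod\nolimits_\cU K_{m(i)}(w_{V_i})\leq N\]
by Lemma \ref{bc}, Lemma \ref{bounded}(1) and the construction of $K$.

Now let $w=(w_1,w_2,\dots)$. By the finite case, each $F(w_1,\dots,w_i)$ embeds over $F$ as a closed subfield of $M$. So their ultraproduct $G$ embeds over $F^\cU$ as a closed subfield of $N=M^\cU$; let $w'$ be the image of $w$. We have $F^\cU(w)\subset G\subset F(w)^\cU$, so $F^\cU(w)\leq G$ by Corollary \ref{closure}(2). Also $N_0(a)\leq F^\cU$ by Lemma \ref{types}. Since $F^\cU$ and $F(w)$ are linearly disjoint over $F$, the tuple $w'$ has the required ideal, and Lemma \ref{bc} gives $N_0(a,w')\leq F^\cU(w')\leq N$.
\end{proof}

\begin{prop}\label{tame}
The theory $T$ is \NIP n, and it is stable if $R$ is empty.
\end{prop}

\begin{proof}
Take $\cD=(k,H,R)$. Call a subfield of $M$ admissible if it is closed and contains $M_0$. Condition (C1) follows from \eqref{crit} and Lemma \ref{types}.

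For (C2), use Corollary \ref{closure}(1) to get $A(b)\leq M$. If $F\subset A$ is admissible and the ideal of $b$ over $A$ is defined over $F$, then $F(b)\leq A(b)$ by Lemma \ref{bc}.

For (C3), consider the isomorphisms between admissible subfields, countably generated over $M_0$, which restrict to an automorphism of the substructure $M_0$. They preserve atomic formulas. By Corollary \ref{closure}(1) and Lemma \ref{rich}, they form a back-and-forth system, so they are elementary. Among them are the extensions to $M_0$ of the automorphisms of $\cD$.

We conclude by Proposition \ref{transfer} and Corollary \ref{base}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
By Proposition \ref{tame}, the pure field $K$ is \NIP n, and it is stable if $R$ is empty.

Let $C$ be a curve of genus at least $2$ over $k$. Since $K_0\leq K$, we have $C(K)=C(K_0)$. A point of $C(K_0)\setminus C(k)$ is a non-constant rational map to $C$ from a finite product of curves $C_a$, $a\in P$. Such a point therefore exists exactly when some $C_a$, $a\in P$, dominates $C$. A curve of genus $2$ cannot dominate $C_\star$, so
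\[k=\{x\in K: x^8+1\text{ is a square in }K\}.\]
In particular, $k$ is definable in the pure field $K$. Also $k\neq K$, since the affine line is among the varieties used to build $K_1$.

(2) Take $R$ empty. The displayed equality shows that $K$ is not separably closed. Suppose that $K$ has a non-trivial henselian valuation. Then $x^8+1$ is a square for all $x$ of large enough value, so $k$ contains a non-zero ideal of the valuation ring. Such an ideal generates the field $K$, a contradiction.

(1) Take $R$ random. Let $\chi(s)$ be the ring formula saying that $C_s$ has a point whose first coordinate is not in $k$. Let $s=h_1+\dots+h_n$, with the $h_i\in H$ distinct. By the above and Riemann--Hurwitz, $\chi(s)$ holds exactly when $C_s\cong C_a$ for some $a\in P$.

Such an isomorphism induces a M\"obius transformation taking the branch points of $C_a$ to those of $C_s$. It sends at least four fifth roots of unity to fifth roots of unity, so it is defined over $\Qb$. It must then send the transcendental element $a$ to $s$. Since $H$ is algebraically independent, $a$ and $s$ are sums of the same elements of $H$.

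Hence $\chi(h_1+\dots+h_n)$ holds exactly when $R(h_1,\dots,h_n)$ does. So the ring formula $\chi(x_0+\dots+x_{n-1})$ has \IP{n-1}.
\end{proof}

Let $K$ be the field of Theorem \ref{second}(1). By Theorem \ref{main}, $K((t))$ is strictly \NIP n, both as a pure field and as a valued field. So under Conjecture \ref{LV}, each value of $n$ in Theorem \ref{main} covers non-trivially valued fields which no smaller value does. Whether that conjecture can be removed from Theorem \ref{second} remains open.

\begin{thebibliography}{99}

\bibitem{Abr} D.~Abramovich, \emph{A high fibered power of a family of varieties of general type dominates a variety of general type}, Invent. Math. 128 (1997). Numbering as in arXiv:alg-geom/9604024.

\bibitem{AJ18} S.~Anscombe and F.~Jahnke, \emph{Henselianity in the language of rings}, Ann. Pure Appl. Logic 169 (2018).

\bibitem{AJ24} S.~Anscombe and F.~Jahnke, \emph{Characterizing NIP henselian fields}, J. Lond. Math. Soc. 109 (2024).

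\bibitem{BV} A.~Berenstein and E.~Vassiliev, \emph{Geometric structures with a dense independent subset}, Selecta Math. 22 (2016).

\bibitem{Boi} B.~Boissonneau, \emph{NIP$_n$ CHIPS}, arXiv:2401.04697.

\bibitem{CHM} L.~Caporaso, J.~Harris and B.~Mazur, \emph{Uniformity of rational points}, J. Amer. Math. Soc. 10 (1997).

\bibitem{CH99} Z.~Chatzidakis and E.~Hrushovski, \emph{Model theory of difference fields}, Trans. Amer. Math. Soc. 351 (1999).

\bibitem{Che} A.~Chernikov, \emph{Theories without the tree property of the second kind}, Ann. Pure Appl. Logic 165 (2014).

\bibitem{CH} A.~Chernikov and N.~Hempel, \emph{On $n$-dependent groups and fields II}, arXiv:1912.02385.

\bibitem{CPT} A.~Chernikov, D.~Palac\'in and K.~Takeuchi, \emph{On $n$-dependence}, Notre Dame J. Form. Log. 60 (2019).

\bibitem{CFTY} G.~Conant, J.~Freitag, C.~Terry and J.~Ye, \emph{Progress on the stable fields conjecture}, arXiv:2611.31356.

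\bibitem{Dem} J.-P.~Demailly, \emph{Algebraic criteria for Kobayashi hyperbolic projective varieties and jet differentials}, Proc. Sympos. Pure Math. 62, Part 2 (1997).

\bibitem{DF} S.~Dembner and C.~Franklin, \emph{$\mathbb C(t)$ has the strict order property}, arXiv:2611.30227.

\bibitem{vdD} L.~van den Dries, \emph{Lectures on the model theory of valued fields}, in Lecture Notes in Math. 2111, Springer, 2014.

\bibitem{EP} A.~J.~Engler and A.~Prestel, \emph{Valued fields}, Springer, 2005.

\bibitem{FJ} A.~Fehm and F.~Jahnke, \emph{Recent progress on definability of henselian valuations}, arXiv:1608.02342.

\bibitem{HM} C.~Hacon and J.~McKernan, \emph{Boundedness of pluricanonical maps of varieties of general type}, Invent. Math. 166 (2006).

\bibitem{Jah} F.~Jahnke, \emph{Henselian expansions of NIP fields}, arXiv:1607.02953.

\bibitem{JK} F.~Jahnke and J.~Koenigsmann, \emph{Defining coarsenings of valuations}, arXiv:1501.04506.

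\bibitem{Jav} A.~Javanpeykar, \emph{The Lang--Vojta conjectures on projective pseudo-hyperbolic varieties}, in Arithmetic geometry of logarithmic pairs and hyperbolicity of moduli spaces, Springer, 2020.

\bibitem{JTWY} W.~Johnson, C.-M.~Tran, E.~Walsberg and J.~Ye, \emph{The \'etale-open topology and the stable fields conjecture}, J. Eur. Math. Soc. 26 (2024).

\bibitem{JY} W.~Johnson and J.~Ye, \emph{Curve-excluding fields}, preprint, 2023.

\bibitem{JY26} W.~Johnson and J.~Ye, \emph{Strongly stable fields}, arXiv:2610.41430.

\bibitem{KO} S.~Kobayashi and T.~Ochiai, \emph{Meromorphic mappings onto compact complex spaces of general type}, Invent. Math. 31 (1975).

\bibitem{Lang} S.~Lang, \emph{Hyperbolic and Diophantine analysis}, Bull. Amer. Math. Soc. 14 (1986).

\bibitem{Siu} Y.-T.~Siu, \emph{Extension of twisted pluricanonical sections with plurisubharmonic weight and invariance of semipositively twisted plurigenera for manifolds not necessarily of general type}, in Complex geometry (G\"ottingen, 2000), Springer, 2002.

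\bibitem{Vie} E.~Viehweg, \emph{Die Additivit\"at der Kodaira Dimension f\"ur projektive Faserr\"aume \"uber Variet\"aten des allgemeinen Typs}, J. Reine Angew. Math. 330 (1982).

\end{thebibliography}

\end{document}
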